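\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{hyp}[equation]{Hypothesis}
\newtheorem{notn}[equation]{Notation}
\newcommand\Q{\mathcal Q}
\newcommand\Sp{\mathcal S}
\newcommand\oG{\overline G}
\newcommand\bM{\mathbf M}
\newcommand\bL{\mathbf L}
\newcommand\bZ{\mathbf Z}
\DeclareMathOperator\fix{fix}
\DeclareMathOperator\col{col}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\title{Generalised quadrangles of order $(s,s)$ with a group of automorphisms acting transitively on points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for all sufficiently large $s$, a generalised quadrangle of order $(s,s)$ with a point-transitive group of automorphisms is the symplectic quadrangle $\mathsf W(3,s)$ or its dual. We assume neither primitivity nor flag-transitivity, and we do not assume that $s$ is a prime power.
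\end{abstract}

\section{Introduction}

The generalised polygons of Tits \cite{Tits} are the point-line geometries whose incidence graphs have girth equal to twice their diameter. Diameter $3$ gives the projective planes and diameter $4$ the \emph{generalised quadrangles}. A polygon has \emph{order} $(s,t)$ if there are $s+1$ points on each line and $t+1$ lines on each point, and it is \emph{thick} if $s,t\ge2$. The groups of Lie type of rank two provide the \emph{classical} examples, and a central problem is to decide how much symmetry forces a finite polygon to be classical. Buekenhout and Van Maldeghem \cite{BVM} settled the distance-transitive case. For projective planes, transitivity on points is conjectured to be enough (see \cite{Dem}), but even the flag-transitive case is not finished \cite{K87}.

For quadrangles, Kantor \cite{K91} conjectured that up to duality there are only two non-classical flag-transitive examples, of orders $(3,5)$ and $(15,17)$. Progress has depended on strong local hypotheses, as in \cite{BLS}, or on primitivity. Bamberg, Giudici, Morris, Royle and Spiga \cite{BGMRS} proved that a group which is primitive on both points and lines is almost simple, and is of Lie type if it is also flag-transitive. Burness, Feng and Lu \cite{BFL} have recently shown that under all three of these hypotheses the quadrangle is classical. Point-primitive groups are studied in \cite{BPP}.

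Much less is known about groups that are only transitive on points. There are many non-classical examples of order $(q-1,q+1)$ (see \cite{BG}), so some condition on the order is needed. The closest analogue of a projective plane is a quadrangle with equally many points and lines, that is, one of order $(s,s)$. Earlier work here concerns \emph{regular} groups. Ghinelli \cite{Ghi} conjectured that there is no point-regular group when $s$ is even, and this was proved by Feng \cite{Feng}; see also Swartz \cite{Swa}. We treat arbitrary transitive groups, for $s$ of either parity.

\begin{theorem}\label{main}
There is a constant $s_0$ with the following property. If $\Q$ is a finite generalised quadrangle of order $(s,s)$ with $s>s_0$, and $G$ is a group of automorphisms acting transitively on its points, then $s$ is a prime power and $\Q$ is $\mathsf W(3,s)$ or its dual $\mathsf Q(4,s)$. Moreover, $G$ has a point-transitive normal subgroup $\mathsf{PSp}(4,s)$ or $\mathsf{PSL}(2,s^2)$, the latter only for $\mathsf W(3,s)$.
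\end{theorem}

The second group is imprimitive, so the theorem does not reduce to a statement about primitive groups. The Moore graphs of girth $8$ are the incidence graphs of the quadrangles of order $(s,s)$, so we obtain the following.

\begin{cor}
Kantor's conjecture holds for all but finitely many generalised quadrangles with equally many points and lines. A vertex-transitive or edge-transitive Moore graph of girth $8$ and sufficiently large valency is the incidence graph of some $\mathsf W(3,s)$.
\end{cor}

We do not compute $s_0$, and we do not settle Kantor's conjecture for $s\ne t$. The proof uses the Classification of Finite Simple Groups, but no computer calculation.

Section~\ref{sec:back} collects background results. In Section~\ref{sec:basic} we sharpen Benson's congruence \cite{Ben} to an equality by applying the Brauer construction to the spectral idempotents of $\Q$. This device was used for automorphisms of prime order of strongly regular graphs by Ishida \cite{Ish}. In our setting it severely limits how the factors $s+1$ and $s^2+1$ of the number of points can interact in a centraliser. Sections~\ref{sec:sol} and~\ref{sec:comp} use this to show that, modulo $O_2(G)$, the socle of $G$ is a power of a simple group of Lie type of bounded rank. They also show that each cyclotomic factor of its order contributes to only one of $s+1$ and $s^2+1$. The point stabiliser need not be maximal, and we control it with the theorem of Larsen and Pink \cite{LP}. In Section~\ref{sec:order} an elementary argument, in the spirit of Runge's method, shows that $s$ is a power of the characteristic. Section~\ref{sec:ident} identifies the quadrangle.

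\section{Background and definitions}\label{sec:back}

Throughout, $\Q$ has order $(s,s)$ with $s\ge2$, and
\[ b=s+1,\qquad c=s^2+1,\qquad v=bc. \]
Thus $\Q$ has $v$ points and $v$ lines, $c\equiv2\pmod b$, and $4\nmid c$. We write $\pi$ for the set of odd primes dividing $c$, and $\rho$ for the set of odd primes dividing $b$. Every prime in $\pi$ is congruent to $1$ modulo $4$. The $p$-part and the $p'$-part of an integer $n$ are denoted by $n_p$ and $n_{p'}$.

\subsection{Generalised quadrangles}

\begin{lemma}[{\cite[1.2.3, 2.2.1, 2.3.1, 2.4.1]{PT}}]\label{PT}
The following hold in a thick generalised quadrangle of order $(s,t)$.
\begin{enumerate}
\item[(i)] $s\le t^2$ and $t\le s^2$.
\item[(ii)] A subquadrangle of order $(s',t')$ has $s'=s$ or $s't'\le s$, and dually.
\item[(iii)] The fixed structure of a group of automorphisms has no lines, or has no points, or is a tree, a grid, a dual grid or a thick subquadrangle.
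\end{enumerate}
\end{lemma}

Here a \emph{tree} has a point that lies on all of its lines and is collinear with all of its points, or is the dual of such a structure.

\begin{lemma}\label{fixed}
\begin{enumerate}
\item[(i)] A proper thick subquadrangle of $\Q$ of order $(s',t')$ has $s't'\le s$, and has $O(s^{5/3})$ points and lines.
\item[(ii)] A non-identity automorphism of $\Q$ fixes at most $b^2$ points. If it fixes a point, then it fixes at most $b$ pairwise disjoint lines.
\item[(iii)] $|\mathrm{Aut}(\Q)|\le v^{O(\log\log s)}$. For fixed $\varepsilon>0$, a group fixing the vertices of an ordinary pentagon, and fixing at least $s^\varepsilon$ points or lines, has order at most $v^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from Lemma~\ref{PT}, since a quadrangle of order $(s',t')$ has at most $s't'+1$ pairwise disjoint lines. A fixed structure containing a pentagon is a thick subquadrangle. By Lemma~\ref{PT}(i) and (ii), passing to a larger thick subquadrangle raises $s't'$ to at least $(s't')^{4/3}$. Part (iii) follows by stabilising further points one at a time.
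\end{proof}

\subsection{Asymptotic conventions}

\begin{hyp}\label{hyp}
The pair $(\Q,G)$ runs through an infinite sequence in which $\Q$ has order $(s,s)$, the group $G$ is transitive on the points of $\Q$, and $s\to\infty$.
\end{hyp}

It suffices to show that every such sequence has a subsequence satisfying the conclusion of Theorem~\ref{main}. We therefore pass to subsequences without comment, and \emph{bounded} means bounded along the sequence. For a positive quantity $x$ put
\[ \delta(x)=\lim\frac{\log x}{\log s}, \]
so that $\delta(b)=1$ and $\delta(c)=2$. For a finite set, $\delta$ refers to its cardinality. A positive integer or a group is \emph{small} if $\delta=0$, and \emph{large} otherwise. A rational number is small if it is zero or its numerator and denominator have small absolute value. We write $x\sim y$ if $x/y$ is a small nonzero rational number, and we say that $x$ \emph{nearly divides} $y$ if $y/x$ has small denominator.

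\begin{lemma}\label{NT}
Let $s$ be sufficiently large.
\begin{enumerate}
\item[(i)] If $c=2y^m$ for an integer $y$, then $m\le2$.
\item[(ii)] If $b=2^j$, then there is a prime $\ell\in\pi$ modulo which $2$ has order $8j-4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equation $s^2+1=2y^m$ has no solution with $s>1$ and $m\ge3$ odd \cite{Sto}, and none with $s>239$ and $m=4$ \cite{Lju}. This gives (i). For (ii), put $m=2j-1$. Then $c/2$ is the norm of $\gamma^m-1$ for a suitable associate $\gamma$ of $1+i$ in $\mathbb Z[i]$. By Schinzel's theorem on primitive divisors \cite{Sch}, for large $m$ there is a prime of $\mathbb Z[i]$ modulo which $\gamma$ has order $m$. As $\gamma^4=-4$ and $m$ is odd, $2$ has order $4m$ modulo this prime.
\end{proof}

\subsection{Groups of Lie type}\label{sec:Lie}

We refer to \cite{MT} for standard facts. Let $T$ be a simple group of fixed Lie type over a field of order $q=p^f$, with $q\to\infty$. Let $e$ be the largest index of a cyclotomic polynomial occurring in the formula for $|T|$. The least index of a proper subgroup of $T$ is asymptotic to $q^\mu$, where $\mu$ is given in Table~\ref{tab} (see \cite[Table 4]{GMPS}). Note that $e\le2\mu$ in every case.

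\begin{table}[ht]
\centering
\begin{tabular}{c|cccccc}
$T$&$A_{m-1}$&${}^2A_{m-1}$, $m\ne4$&${}^2A_3$&$B_m$, $C_m$&$D_m$&${}^2D_m$\\ \hline
$e$&$m$&$2m$ ($m$ odd), $2m-2$ ($m$ even)&$6$&$2m$&$2m-2$&$2m$\\
$\mu$&$m-1$&$2m-3$&$4$&$2m-1$&$2m-2$&$2m-2$
\end{tabular}

\medskip
\begin{tabular}{c|cccccccccc}
$T$&${}^2B_2$&${}^2G_2$&$G_2$&${}^3D_4$&${}^2F_4$&$F_4$&$E_6$&${}^2E_6$&$E_7$&$E_8$\\ \hline
$e$&4&6&6&12&12&12&12&18&18&30\\
$\mu$&2&3&5&9&10&15&16&21&27&57
\end{tabular}
\caption{The invariants $e$ and $\mu$.}\label{tab}
\end{table}

For bounded $k$, the group $T^k$ is a central quotient of $M=\bM^F$, where $\bM$ is a simply connected semisimple algebraic group and $F$ is a Steinberg endomorphism. We have $|M|_{p'}=\prod\Phi^{a_\Phi}$, where the \emph{order factors} $\Phi$ are cyclotomic polynomials in $q$. For Suzuki and Ree groups we factorise these further as polynomials in $\sqrt{pq}$. Distinct order factors have bounded greatest common divisor. For each $\Phi$, some $F$-stable torus of $\bM$ has a group of $F$-fixed points $S_\Phi$ of order $\Phi^{a_\Phi}$ \cite{BM}.

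We \emph{assign} each prime $\ell\ne p$ dividing $|M|$ to an order factor $\Phi(\ell)$ whose $\ell$-part is largest. Then
\begin{equation}\label{sylow}
\prod_\ell|M:S_{\Phi(\ell)}|_\ell\quad\text{is bounded.}
\end{equation}
For a divisor $n$ of $|M|$, let $n_\Phi$ be the product of the $n_\ell$ over the primes assigned to $\Phi$.

\begin{lemma}\label{LP}
Let $Y$ be a subgroup of $M$ of index $n$, and suppose that $0<\delta(q)<\infty$. There exist an $F$-stable Levi subgroup $\bL$ of $\bM$, with connected centre $\bZ$, a subgroup $Z_0$ of $Y\cap\bZ^F$, and a section $D$ of $Y\cap\bL^F$, such that:
\begin{enumerate}
\item[(i)] $D$ is a direct product of boundedly many large simple groups of Lie type of bounded rank in characteristic $p$;
\item[(ii)] $|Y:O_p(Y)|\sim|Z_0||D|$;
\item[(iii)] either $Z_0$ is large or $\bL=\bM$.
\end{enumerate}
Moreover, $\delta(n_p)\le\delta(n_{p'})$.
\end{lemma}

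\begin{proof}
By \cite[Theorem 0.2]{LP}, $Y$ has normal subgroups $Y_1\ge Y_2\ge Y_3$ such that $|Y:Y_1|$ is bounded, $Y_1/Y_2$ is a direct product of simple groups of Lie type in characteristic $p$, $Y_2/Y_3$ is an abelian $p'$-group, and $Y_3$ is a $p$-group. The number and the ranks of the simple factors are bounded. Let $D$ be the product of the large ones, and let $Z$ be a complement to $Y_3$ in $Y_2$. If $Z$ is small, take $Z_0=1$ and $\bL=\bM$.

Suppose that $Z$ is large. The subgroup $Z^m$ of $m$th powers lies in a torus for some bounded $m$. As $m$ is replaced by multiples, the connected centraliser of $Z^m$ can grow only a bounded number of times, and its centre always has a bounded number of components. Hence there is a bounded $m$ such that $Z_0=Z^m$ lies in the connected centre of $\bL=C_{\bM}(Z_0)^\circ$. Thus $\bL$ is a Levi subgroup. By the Frattini argument $N_{Y_1}(Z_0)$ covers $Y_1/Y_2$. It normalises $\bL$, so it has a subgroup of bounded index inside $\bL$. This proves (i)--(iii).

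Let $S$ be a maximal torus of $M$. By Jordan's theorem, a $p'$-subgroup of $M$ has order $O(|S|)$. Apply this to a Hall $p'$-subgroup of the preimage in $Y_1$ of a maximal torus of $D$. We obtain $\delta(|Y|_{p'})\le\delta(S)+\delta(|Y|_p)$. Since $\delta(|M|_{p'})=\delta(S)+\delta(|M|_p)$, the last assertion follows.
\end{proof}

\section{Some basic deductions from the eigenvalues of the quadrangle}\label{sec:basic}

Let $A$ be the sum of $bI$ and the adjacency matrix of the collinearity graph of $\Q$. Its eigenvalues are $b^2$, $2s$ and $0$. Let $V$ be the $2s$-eigenspace, of dimension $sb^2/2$, and let $\chi$ be the integer-valued character of $\mathrm{Aut}(\Q)$ on $V$.

For an automorphism $\theta$, let $\fix(\theta)$ be its number of fixed points, and let $\col(\theta)$ be the number of points that it moves to a different, collinear point. Let $h(\theta)$ be the number of flags $(\alpha,L)$ with $\alpha^\theta$ on $L$. Taking the trace of $\theta A$ gives Benson's equation
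\begin{equation}\label{benson}
h(\theta)=b\fix(\theta)+\col(\theta)=b^2+2s\chi(\theta).
\end{equation}
Note that $h(\theta)$ equals $h(\theta^{-1})$ computed in the dual quadrangle. If $\theta$ fixes $v'$ points, $l'$ lines and $f'$ flags, then
\begin{equation}\label{lower}
h(\theta)\ge b(v'+l')-f',\qquad\text{with equality if $\theta$ is an involution.}
\end{equation}

The next lemma is a special case of the character formula for direct summands of permutation lattices; see \cite{Bro} and \cite[Section 5.10]{Lin}.

\begin{lemma}\label{brauer}
Let $\ell$ be a prime, and let $E$ be an idempotent rational matrix with denominators prime to $\ell$, commuting with the matrix of a permutation $\theta$.
\begin{enumerate}
\item[(i)] If the $\ell$-part of $\theta$ is fixed-point-free, then $\mathrm{tr}(\theta E)=0$.
\item[(ii)] If $\theta$ has order $\ell$, then $\mathrm{tr}(\theta E)$ is the rank modulo $\ell$ of the principal submatrix of $E$ indexed by the fixed points of $\theta$.
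\end{enumerate}
\end{lemma}

\begin{theorem}\label{exact}
Let $\theta$ be an automorphism of $\Q$ and let $\ell\in\pi\cup\rho$.
\begin{enumerate}
\item[(i)] Suppose that the $\ell$-part of $\theta$ is fixed-point-free. If $\ell\in\pi$, then $\chi(\theta)=-1$ and $\col(\theta)=c$. If $\ell\in\rho$, then $\chi(\theta)=0$ and $\col(\theta)=b^2$.
\item[(ii)] If $\theta$ has order $\ell$, then $\fix(\theta)\le4s$.
\item[(iii)] If $\theta$ has order $\ell\in\pi$ and fixes a point or a line, then its fixed structure is a thick subquadrangle of order $(s',t')$, where $\ell\nmid s'+1$, $\ell\mid s't'+1$ and $s't'=O(s^{2/3})$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $J$ be the all-one matrix. If $\ell\in\pi$, let $E=(A-J/b)/2s$, the projection onto the sum of $V$ and the constant vectors. If $\ell\in\rho$, let $E=(A-bJ/c)/2s$, the projection onto $V$. In each case the denominators are prime to $\ell$, so (i) follows from Lemma~\ref{brauer}(i) and \eqref{benson}.

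Let $\theta$ have order $\ell$. The number of fixed elements incident with a given fixed element is congruent to $b$ modulo $\ell$. It is therefore not $1$ or $2$, and it is not $0$ if $\ell\in\pi$. If $\theta$ fixes a point but no line, then $\ell\in\rho$ and the dual of (i) gives $h(\theta)=b^2$, so $\fix(\theta)\le b$. It remains to consider a thick fixed subquadrangle $\Q'$, of order $(s',t')$ with $s'\equiv t'\equiv s\pmod\ell$.

The submatrix of $E$ on the points of $\Q'$ is congruent modulo $\ell$ to the corresponding projection for $\Q'$. By Lemma~\ref{brauer}(ii), $\chi(\theta)$ is the dimension of the analogue of $V$ for $\Q'$, namely $s't'(s'+1)(t'+1)/(s'+t')$. Substituting this into \eqref{benson} and \eqref{lower} gives
\[ s^2-s\,\frac{(s't'+1)(s'^2+t'^2)}{s'+t'}+s'^2t'^2\ge0. \]
Since $s't'\le s$, it follows that $(s't'+1)(s'+t')\le4s$. This proves (ii) and (iii).
\end{proof}

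A \emph{$\pi$-derangement} is a fixed-point-free element whose order is a power of a prime in $\pi$. We define \emph{$\rho$-derangements} in the same way.

\begin{cor}\label{cent}
Let $G$ be point-transitive and let $\theta\in G$.
\begin{enumerate}
\item[(i)] If $\theta$ is a $\pi$-derangement, then $b$ divides $|\theta^G|$, and every subgroup of $C_G(\theta)$ of prime power order has an orbit on points of length dividing $c$.
\item[(ii)] If $\theta$ is a $\rho$-derangement, then the odd part of $c$ divides $|\theta^G|$.
\end{enumerate}
\end{cor}

\begin{proof}
By transitivity, $v$ divides $\col(\theta)|\theta^G|$. Also, $C_G(\theta)$ preserves the set of points counted by $\col(\theta)$. Now apply Theorem~\ref{exact}(i).
\end{proof}

\section{Soluble normal subgroups}\label{sec:sol}

From now on we assume Hypothesis~\ref{hyp}.

\begin{notn}
Let $K=O_2(G)$ and $\oG=G/K$, and let $\Sigma$ be the set of $K$-orbits on points.
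\end{notn}

\subsection{Normal $2$-subgroups}

\begin{lemma}\label{O2}
If $K\ne1$, then $G$ preserves a spread $\Sp$ (a partition of the points into $c$ lines), and $K$ is the kernel of the action on $\Sp$. Moreover, $K$ is semiregular on points, so $|K|$ divides $b$.
\end{lemma}

\begin{proof}
The $K$-orbits have a common length $n>1$, which is a power of $2$ dividing $v$. So $s$ is odd and $n$ divides $2b$.

Suppose that $n\ge b$, so that $b=2^j$. The pointwise stabiliser $K_1$ in $K$ of a pentagon has index at most $(2b)^5$. It has at least $c/2$ orbits, and each of its non-identity elements fixes $O(s^{5/3})$ points. The orbit-counting lemma gives $|K_1|\le3b$, so $|K|\le2^{6j+7}$. Let $\theta\in G$ have order $\ell$, with $\ell$ as in Lemma~\ref{NT}(ii). Then $\theta$ acts trivially on the Frattini quotient of $K$, so it centralises $K$. By Corollary~\ref{cent}(i), it has a fixed point. Now $\fix(\theta)$ is divisible by $n$, and also by $\ell$ by Theorem~\ref{exact}(iii). This contradicts $\fix(\theta)\le4s$.

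Hence $n\le s$. Suppose that each point is collinear with $u$ other points of its $K$-orbit. The trace of $A$ on the $K$-invariant vectors is $(v/n)(b+u)$, and is congruent to $b^2$ modulo $2s$. So $u\equiv n-1\pmod s$, which forces $u=n-1$. Each $K$-orbit therefore lies on a line fixed by $K$. As $K$ fixes no point, its fixed lines form a spread $\Sp$.

The kernel of $G$ on $\Sp$ is semiregular by Lemma~\ref{fixed}(ii). An element of odd prime order in it would be a $\rho$-derangement with $\col=v$, contrary to Theorem~\ref{exact}(i). So the kernel is $K$.
\end{proof}

Thus $\oG$ acts faithfully and transitively on $\Sigma$, and $|\Sigma|=v/|K|\ge c$. Derangements in $\oG$ always refer to this action. Let $d$ be the least common multiple of the prime powers $\ell^a$, with $\ell\in\pi$, for which $\oG$ has an $\ell$-element whose $\ell^{a-1}$th power is fixed-point-free.

\begin{lemma}\label{quot}
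\begin{enumerate}
\item[(i)] An element of $\oG$ of odd prime order $\ell$ fixes at most a proportion $b/c$ of $\Sigma$. It fixes at most $4s$ members of $\Sigma$ if $\ell\mid v$, and at most $b$ lines of $\Sp$ if $K\ne1$.
\item[(ii)] A $\rho$-derangement in $\oG$ has at least $c/2$ conjugates. Every element of odd prime order $\ell\notin\pi$ has at least $c/b$ conjugates.
\item[(iii)] A subgroup of $\oG$ of prime power order that centralises a $\pi$-derangement has an orbit on $\Sigma$ of length dividing $c$. For a normal subgroup that centralises a $\pi$-derangement, the common orbit length divides $c$.
\item[(iv)] If $|K|\sim b$, then $d$ is small.
\end{enumerate}
\end{lemma}

\begin{proof}
An element $y\in\oG$ of odd prime power order lifts to an element $\theta\in G$ of the same order, and $C_G(\theta)$ maps onto $C_{\oG}(y)$. Each member of $\Sigma$ fixed by $y$ contains exactly $|C_K(\theta)|$ fixed points of $\theta$.

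If $\theta$ has prime order and fixes a line but no point, then it is a $\rho$-derangement, and $\col(\theta)=b^2$ shows that it fixes at most $b$ lines. Part (i) now follows from Lemma~\ref{fixed}(ii) and Theorem~\ref{exact}(ii). An element $y$ with a fixed point fixes at least a proportion $1/|y^{\oG}|$ of $\Sigma$, so (ii) follows from (i) and Corollary~\ref{cent}(ii). Part (iii) follows from Corollary~\ref{cent}(i); for a normal subgroup, apply it to each Sylow subgroup.

Suppose that $\theta'=\theta^{\ell^{a-1}}$ is a $\pi$-derangement, where $\theta$ is an $\ell$-element. Then $|C_K(\theta')|\le2$ by Corollary~\ref{cent}(i). All orbits of $\langle\theta\rangle$ on points and on $K\setminus C_K(\theta')$ have length divisible by $\ell^a$. Hence $d$ divides both $c$ and $(|K|-1)(|K|-2)$. If $b=\kappa|K|$, then $c\equiv(i\kappa-1)^2+1$ modulo $|K|-i$ for $i=1,2$. This proves (iv).
\end{proof}

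\subsection{Normal subgroups of odd order}

\begin{lemma}\label{abelian}
A nontrivial elementary abelian normal $\ell$-subgroup $E$ of $\oG$ is semiregular on $\Sigma$, and $\ell\in\pi$.
\end{lemma}

\begin{proof}
The $E$-orbits have a common length $n>1$, and $\ell$ is odd, so $\ell\in\pi\cup\rho$. Suppose that $E$ is not semiregular. Orbit counting gives $|\Sigma|/n\le|\Sigma|/3n+4s$, so $|\Sigma|\le6sn$. If $\ell\in\rho$, then $n$ divides $b/|K|$, so $|\Sigma|\ge cn$, a contradiction. If $\ell\in\pi$, take $1\ne y\in E$ with a fixed point. Its number of fixed points is divisible by $n$, so $n=O(s^{2/3})$ by Theorem~\ref{exact}(iii). This contradicts $|\Sigma|\ge c$.

So $E$ is semiregular. If $\ell\in\rho$, then $|E|\le b$, contrary to Lemma~\ref{quot}(ii).
\end{proof}

\begin{lemma}\label{smallK}
If $|K|\le2$, then the Fitting subgroup of $\oG$ is trivial.
\end{lemma}

\begin{proof}
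Suppose not. As $K$ is central, $G$ has a nontrivial semiregular elementary abelian normal subgroup $E$ of order $\ell^m$, with $\ell\in\pi$. By Corollary~\ref{cent}(i), $|E|\equiv1\pmod b$. So $c/|E|$ is less than $b$ and congruent to $2$ modulo $b$. Thus $|E|=c/2$, the group $E$ has $2b$ orbits, and $m\le2$ by Lemma~\ref{NT}(i).

By Theorem~\ref{exact}(i), each $E$-orbit induces a graph of valency $(|E|-1)/b=(s-1)/2$. The orbit has odd size, so this valency is even and $b/2$ is odd. Averaging $\chi$ over $E$ shows that the fixed space $V^E$ has dimension $b$.

\smallskip\noindent\emph{The structure of $G$.}
The orbits of $C_G(E)$ have length dividing $c$. Suppose that $\theta\in C_G(E)$ has odd prime order and fixes a point. Then $\fix(\theta)\ge c/2$, so its order is not in $\rho$, and it fixes a line. As $E$ is semiregular on lines, $\theta$ fixes at least $c/2$ lines. No proper fixed structure has this many points and this many lines. Hence $C_G(E)/E$ is a $2$-group, so $C_G(E)=E\times K$ and $H=G/EK$ embeds in $\mathsf{GL}(m,\ell)$.

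Suppose that $m=2$. By Theorem~\ref{exact}(iii), no element of order $\ell$ fixes a point, so $H$ is an $\ell'$-group. Write $b/2=b_1b_2$ with $b_1\mid\ell-1$ and $b_2\mid\ell+1$. Since $(\ell\pm1)/b$ tends to the irrational number $1/\sqrt2$, both $b_1$ and $b_2$ tend to infinity. As $b_2$ divides $|H|$, Dickson's list of subgroups gives $H\le\mathsf{\Gamma L}(1,\ell^2)$.

So $H\le\mathsf{\Gamma L}(1,\ell^m)$ for both values of $m$, and $\ell^m-1=b(s-1)/2$. A complement $N$ to $E$ in $G$ therefore has a cyclic normal Hall $\rho$-subgroup $O$ of order $b/2$. This subgroup contains a scalar $\varphi\ne1$, which is central in $N$. The group $EO$ is semiregular with four orbits, and averaging $\chi$ gives $\dim V^{EO}=2$.

Choose a $2$-subgroup $S$ of $N$ that is minimal subject to being transitive on these four orbits. It induces a regular group on them, and the kernel $S_1$ lies in the Frattini subgroup of $S$.

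\smallskip\noindent\emph{The case $S_1=1$.}
The module $V^{EO}$ is a rational submodule of the regular $S$-module with no trivial constituent, so some involution $z\in S$ acts on it as $-1$. Thus $\chi$ has average $-2$ on the coset $zEO$. An element of this coset with nontrivial odd part has $\chi\ge-1$ by Theorem~\ref{exact}(i). Any other element is a fixed-point-free involution. If it fixes $l'$ lines, then $bl'=b^2+2s\chi$, so $l'\equiv1\pmod s$. Also $l'$ is even, because $v$ is. Hence $l'\ge b$ and $\chi\ge0$. The average cannot be $-2$.

\smallskip\noindent\emph{The case $S_1\ne1$.}
The group $S_1$ fixes a point, so it meets $K$ trivially and embeds in $\mathsf{GL}(1,\ell^m)$. It is therefore cyclic and normal in $OS$, and it fixes every $E$-orbit. Its involution $\tau$ inverts $E$, so it fixes exactly one point in each $E$-orbit, and $OS/S_1$ is regular on these $2b$ points. All elements of $\tau E$ are conjugate, so $\chi(\tau)=\dim V^E=b$.

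Suppose that each fixed point of $\tau$ lies on $t'+1$ fixed lines. By \eqref{benson} and \eqref{lower}, $\tau$ fixes $b+2t'$ lines. Its fixed structure is not a tree, because each fixed element is incident with an even number of fixed elements. It is not a dual grid, which would have $b^2$ lines. If it were thick, then $(s'+1)(s't'+1)=2b$ and $(t'+1)(s't'+1)=b+2t'$, so $s't'+1$ would divide $4t'$, which is impossible. So it is a grid with $2b$ points and $b+2$ lines, that is, a $2\times b$ grid.

Choose $\sigma\in S$ interchanging the two long lines of the grid, and put $y=\sigma\varphi$. By Theorem~\ref{exact}(i), $\chi$ vanishes on $yE$. So $yA$ has trace $b^2$ on the $E$-invariant vectors. This trace is $\sum_\alpha u(\alpha)$, where $\alpha$ runs over the grid and $u(\alpha)$ is the number of points collinear with $\alpha$ in the $E$-orbit of $\alpha^y$.

The points $\alpha$ and $\alpha^y$ are not collinear, for otherwise $y^2$, and hence $\varphi$, would fix $\alpha$. So $\tau$ pairs off the points counted by $u(\alpha)$, and $u(\alpha)$ is even. Since $S$ centralises $y$ modulo $S_1$, the function $u$ is constant on the $S$-orbits in the grid, which have length $4$. Thus $8$ divides $b^2$, although $b/2$ is odd.
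\end{proof}

\begin{lemma}\label{fitting}
If the Fitting subgroup of $\oG$ is nontrivial, then it is a small cyclic $\pi$-group and $|K|\sim b$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{abelian} and~\ref{smallK}, the Fitting subgroup is a $\pi$-group and $|K|\ge4$. No subgroup $C_\ell\times C_\ell$ of $\oG$ with $\ell\in\pi$ is semiregular. Indeed, after lifting such a group to $G$, the centralisers in $K$ of its non-identity elements would generate $K$. Each has order at most $2$ and so is centralised by the whole group, giving $|K|\le2$.

By Lemma~\ref{abelian}, all abelian normal subgroups of $\oG$ are now cyclic. Let $E$ be one of prime order $\ell$. It acts nontrivially on the Frattini quotient $W$ of $K$, and $\dim W\le\log_2b$. The group $\oG/C_{\oG}(E)$ permutes semiregularly the nontrivial characters of $E$ occurring in $W$, so it is small. By Lemma~\ref{quot}(iii), the orbits of $C_{\oG}(E)$ have length dividing $c$. Hence $|K|\sim b$, and $d$ is small.

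If $O_\ell(\oG)$ is not cyclic, then by P.~Hall's theorem \cite[5.4.9]{Gor} it has a characteristic extraspecial subgroup of exponent $\ell$ and order $\ell^{1+2m}$. Its action on $W$ gives $\ell^m\le\log_2b$. Its elements then have a small number of conjugates, so it is semiregular by Lemma~\ref{quot}(i). This contradicts the first paragraph. So the Fitting subgroup is cyclic and semiregular, and its order divides $d$.
\end{proof}

\section{The components}\label{sec:comp}

\begin{lemma}\label{components}
The group $\oG$ has a bounded, nonzero number of components. Each is of Lie type, of bounded rank over a field of large order, and fixes no member of $\Sigma$. Their product has small index in $\oG$.
\end{lemma}

\begin{proof}
Let the components be $T_1,\dots,T_k$. Each contains an element of prime order congruent to $3$ modulo $4$; for a Suzuki group take a divisor of $q-1$, and otherwise take $3$. So $k|T_i|\ge c/b$ by Lemma~\ref{quot}(ii). Lemma~\ref{fixed}(iii) now shows in turn that $k$ is small, that $\delta(T_i)\ge1$, and that $k=O(\log\log s)$.

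The generalised Fitting subgroup contains its centraliser, the Fitting subgroup is small and cyclic, and $|\mathrm{Out}(T_i)|=O(\log|T_i|)$. So $T_1\cdots T_k$ has small index, and $k\ge1$. If some $T_i$ fixed a member of $\Sigma$, it would fix a whole orbit of this product pointwise, contrary to Lemma~\ref{quot}(i).

Let $T$ be a component. Its centre is a $\pi$-group, and does not affect the following counts of elements of order $3$. Clearly $T$ is not sporadic. If $T$ is alternating of degree $m$, then Lemma~\ref{quot}(ii) applied to a $3$-cycle gives $\delta(m)\ge1/3$, contrary to Lemma~\ref{fixed}(iii).

Suppose that $T$ is classical of dimension $m\to\infty$ over a field of order $q$. An element of order $3$ whose fixed space has bounded codimension has $q^{O(m)}$ conjugates in $T$. Hence $v\le q^{O(m)}$, and the stabiliser $Y$ in $T$ of a member of $\Sigma$ has index at most $q^{O(m)}$.

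By \cite{Lie}, a maximal subgroup of $T$ lies in a geometric Aschbacher class, or is alternating or symmetric of degree $m+1$ or $m+2$, or has order $q^{O(m)}$. So one of index $q^{O(m)}$ stabilises a subspace of bounded dimension or codimension, or is an orthogonal subgroup of a symplectic group. In each case it has index at least $q^{m-O(1)}$, and contains a naturally embedded classical group of dimension $m-O(1)$. Intersect $Y$ with this group and repeat. Each step divides the index by at least $q^{m-O(1)}$. So after boundedly many steps we find such a group $T_0$ inside $Y$.

Take $y\in T_0$ of order $3$ with fixed space of bounded codimension. Then $|y^{T_0}|\ge q^{-O(1)}|y^T|$. Up to a small factor, $y$ therefore fixes a proportion at least $q^{-O(1)}$ of $\Sigma$. But $v\ge q^{m-O(1)}$, so $q$ is small. This contradicts Lemma~\ref{quot}(i).

So the ranks are bounded and the fields are large. Finally, $T_k$ has a large orbit on points if $K=1$, and on $\Sp$ if $K\ne1$. Choose a pentagon with a vertex in this orbit, or on a line of it. Its pointwise stabiliser in the preimage of $T_1\cdots T_{k-1}$ fixes every member of the orbit. By Lemma~\ref{fixed}(iii), $|T_1\cdots T_{k-1}|\le v^{O(1)}$, so $k$ is bounded.
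\end{proof}

\begin{lemma}\label{two}
Let $T$ and $T'$ be distinct components of $\oG$ with $|T|\le|T'|$. Then every element $y\in T$ of prime order $\ell\in\pi$ is fixed-point-free.
\end{lemma}

\begin{proof}
Suppose not, and put $C=C_{\oG}(T)$. The subgroup $TC$ has small index in $\oG$.

First let $K=1$, and let $y$ fix $\alpha$. Since $\fix(y)\le4s$, we have $\delta(y^T)\ge2$ and $|\alpha^C|\le4s$. The second inequality gives $\delta(\alpha^T)\ge2$. Every centraliser in $T$ is large, so $\delta(T')\ge\delta(T)>2$, and hence $H=T'_\alpha$ has $\delta(H)>1$.

The group $H$ fixes $\alpha^T$ pointwise. By Lemmas~\ref{PT} and~\ref{fixed}, the fixed structure of a non-identity element of $H$ has no lines, or is a grid, or is a tree with a unique central point. The last is impossible, since $T$ would fix that point. If a grid occurs, then $H$ itself fixes a grid, and so it fixes both grid lines through $\alpha$. In every case $H$ is semiregular on the lines through $\alpha$ that it does not fix. Thus $|H|\le b$, a contradiction.

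Now let $K\ne1$. By Theorem~\ref{exact}(iii), $y$ fixes $O(s^{2/3})$ lines of $\Sp$; let $L$ be one of them. As before, $\delta(T')\ge4/3$, $\delta(L^C)\le2/3$ and $\delta(L^T)\ge4/3$. The group $T'_L$ fixes every line in $L^T$, so it is a $2$-group by Lemma~\ref{quot}(i). Therefore $\delta(|T'|_{2'})\le\frac12\delta(T')$. This is false for a group of Lie type of bounded rank over a large field.
\end{proof}

\begin{notn}\label{class}
Given a conjugacy class of components of $\oG$, let $M=\bM^F$ be the group of simply connected type that maps onto their product. We use the notation of Section~\ref{sec:Lie}, and let $n=n(M)$ be the common length of the $M$-orbits on $\Sigma$.
\end{notn}

By Lemmas~\ref{components} and~\ref{LP}, $n_{p'}$ is large.

\begin{lemma}\label{sides}
Let $\Phi$ be an order factor of $M$.
\begin{enumerate}
\item[(i)] If the $\pi$-part of $n_\Phi$ is large, then $S_\Phi$ contains a $\pi$-derangement, and $d$ is large.
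\item[(ii)] The number $n_\Phi$ nearly divides $b$ or nearly divides $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the class has more than one component, then (i) follows from Lemma~\ref{two}, applied to the part of $S_\Phi$ in one component. So suppose that there is only one. Let $\ell\in\pi$ be assigned to $\Phi$, and let $P$ be the Sylow $\ell$-subgroup of $S_\Phi$. Its rank is at most the rank $r$ of $\bM$.

We count the elements of $P$ that have fixed points. Choose a Sylow $\ell$-subgroup $R$ of a stabiliser in $M$ so that $R$ and $P$ lie in a common Sylow subgroup. By \eqref{sylow}, $|R:R\cap P|$ is bounded. So if $y\in P$ has a fixed point, then a fixed bounded power of $y$ is $\mathrm{Aut}(M)$-conjugate to an element of $R\cap P$.

Elements of a maximal torus of $\bM$ that are conjugate in $\bM$ are conjugate under the Weyl group. There are boundedly many graph automorphisms. Up to conjugacy, field automorphisms act on the torus as power maps, which preserve every subgroup. Hence this power of $y$ lies in one of boundedly many subgroups of order at most $|R|$. It follows that at most $C|P|/n_\ell$ elements of $P$ have fixed points, where $C$ is bounded independently of $\ell$.

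The map $y\mapsto y^{\ell^{a-1}}$ on $P$ has fibres of size at most $\ell^{(a-1)r}$. So whenever $n_\ell>C\ell^{(a-1)r}$, its image contains a derangement and $\ell^a$ divides $d$. In particular, $d_\ell\ge n_\ell^{1/2r}$ whenever $n_\ell>C^2$. The other primes make a bounded contribution to $n_\Phi$, and (i) follows.

If the $\pi$-part of $n_\Phi$ is small, then $n_\Phi$ nearly divides $b$. Otherwise $S_\Phi$ centralises a $\pi$-derangement, so each of its Sylow subgroups has an orbit of length dividing $c$. Every orbit of its Sylow $\ell$-subgroup has length at least $n_\ell/|M:S_\Phi|_\ell$. By \eqref{sylow}, $n_\Phi$ nearly divides $c$.
\end{proof}

If $c$ nearly divides $n$, then the $\pi$-part of $n_{p'}$ is large. Otherwise we would have $\delta(n_p)\ge2$ and $\delta(n_{p'})\le1$, contrary to Lemma~\ref{LP}. Thus
\begin{equation}\label{hasder}
\text{if $c$ nearly divides $n(M)$, then $M$ contains a $\pi$-derangement.}
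\end{equation}

\begin{theorem}\label{socle}
The group $\oG$ has a unique minimal normal subgroup $T^k$. Here $k$ is bounded, and $T$ is simple of Lie type, of bounded rank over a field of large order $q=p^f$. If $|K|\ge4$, then $p=2$.
\end{theorem}

\begin{proof}
We cannot have $|K|\sim b$. For then each $n(M)$ would nearly divide $c$, so $d$ would be large by Lemma~\ref{sides}(i), contrary to Lemma~\ref{quot}(iv). By Lemma~\ref{fitting}, the Fitting subgroup of $\oG$ is trivial.

By Lemma~\ref{components}, $|\Sigma|$ nearly divides the product of the numbers $n(M)$ over all classes of components. Let $T'$ be a component of largest order. If another component has order divisible by a prime in $\pi$, then it contains a $\pi$-derangement by Lemma~\ref{two}. Otherwise $T'$ is normal and \eqref{hasder} applies to it. So some class $M_1$ contains a $\pi$-derangement.

Suppose that there are other classes. For each of them, $n(M)$ divides $c$ by Lemma~\ref{quot}(iii), so $M$ contains a $\pi$-derangement by Lemma~\ref{sides}(i). Then $n(M_1)$ divides $c$ as well. This gives $|K|\sim b$, which we have excluded. So there is only one class.

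If $|K|\ge4$, then a $\pi$-derangement acts nontrivially on $K$. So $T$ has a nontrivial representation in characteristic $2$ of degree at most $\log_2b$. For $p$ odd and $q$ large, such a degree is at least $(q-1)/2$ by \cite{LS}. Hence $p=2$.
\end{proof}

Since $\oG\le\mathrm{Aut}(T)\wr S_k$, we also note that
\begin{equation}\label{outer}
\text{a prime divisor of $|\oG|$ that exceeds $f$ and tends to infinity divides $|T|$.}
\end{equation}

\section{The order of the quadrangle}\label{sec:order}

In this section we show that $s$ is a power of $p$. Let $M$ and $n$ be as in Notation~\ref{class}, and apply Lemma~\ref{LP} to the stabiliser $Y$ in $M$ of a member of $\Sigma$. Put
\[ z=|\bZ^F|,\qquad w=z/|Z_0|,\qquad u=\bigl(|\bL^F:\bZ^F|/|D|\bigr)_{p'},\qquad \psi=|M:\bL^F|_{p'}\,u. \]
These are integers, and $n_{p'}\sim\psi w$.

Using Lemma~\ref{sides}(ii), call $\Phi$ a \emph{$b$-factor} if $n_\Phi$ nearly divides $b$, and a \emph{$c$-factor} otherwise. Write $\psi=\psi_b\psi_c$, $w=w_bw_c$ and $z=z_bz_c$, according to the factors to which the primes are assigned. We have $v\sim|K|n$, and $|K|$ is at most $2$ or a power of $p$. Therefore
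\begin{equation}\label{split}
b\sim p^i\psi_bw_b,\qquad c\sim p^j\psi_cw_c,
\end{equation}
where $i=0$ or $j=0$.

\subsection{Polynomial divisors}

Let $q'=p^{f'}$ be the field order of a simple factor of $D$. By Zsigmondy's theorem, $f'$ divides a bounded multiple of $f$. As $q'$ is large, we may assume that $f'/f$ is a constant rational number.

Fix $\eta>0$. We can choose a large power $x$ of $p$ with two properties:
\begin{itemize}
\item each of $q$, the numbers $q'$, and (for Suzuki and Ree groups) $\sqrt{pq}$ is a small multiple of a power of $x$;
\item every power of $p$ is a power of $x$ times an integer with $\delta\le\eta$.
\end{itemize}
If $f$ is bounded, take $x=p$ and $m=f$. Otherwise take $x=p^{\lfloor f/m\rfloor}$ for a fixed, sufficiently large and divisible $m$. In both cases $q=\kappa x^m$ with $\kappa$ small.

In this section a \emph{polynomial} is an element of $\mathbb Q[X]$ of bounded degree with small coefficients. This class is closed under division with remainder and under taking monic factors. A nonzero polynomial $P$ satisfies $\delta(|P(x)|)=\delta(x)\deg P$. It follows that $P$ divides $R$ whenever $P(x)$ nearly divides $R(x)$. Also, the values of coprime polynomials have only small common divisors.

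The order factors of $M$ are values at $x$ of polynomials whose roots lie on the circle $\kappa|X|^m=1$. Up to small factors, $|D|$ is the value of a polynomial, and hence so are $\psi$, $\psi_b$, $\psi_c$, $z_b$ and $z_c$. The numbers $w_b$ and $w_c$ need not be. The next lemma shows that this does not matter when they are not too big.

\begin{lemma}\label{runge}
Let $B$ and $C$ be monic polynomials such that $B(x)$ nearly divides $b$, $C(x)$ nearly divides $c$, and $\delta(B(x))+\delta(C(x))>2$. Then $s$ is a power of $p$.
\end{lemma}

\begin{proof}
The polynomials $B$ and $C$ are coprime, and $B$ is not constant. Choose $R$ with $CR\equiv2\pmod B$ and $\deg R<\deg B$. Since $c\equiv2\pmod b$, the number $c/C(x)-R(x)$ is nearly divisible by $B(x)$. Both of its terms have smaller $\delta$ than $B(x)$, so it is zero. Thus $c=\gamma(x)$, where $\gamma=CR$.

Fix $N$ with $N\delta(B(x))>1$. By Hensel's lemma there is a polynomial $\beta$, divisible by $B$ and of degree less than $N\deg B$, such that $\beta(\beta-2)\equiv\gamma-2\pmod{B^N}$. As $b(b-2)=c-2$, the product $(b-\beta(x))(b+\beta(x)-2)$ is nearly divisible by $B(x)^N$. The second factor has only small common divisors with $B(x)$. So the first factor is nearly divisible by $B(x)^N$, and comparing sizes shows that it is zero. Hence $b=\beta(x)$ and $\gamma=(\beta-1)^2+1$.

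Now $bc$ nearly divides $|M|$ times a power of $p$. So all nonzero roots of $\beta\gamma$ lie on the circle $\kappa|X|^m=1$. Put $U=\kappa^{1/m}X$ and write $\beta=\beta_0+\dots+\beta_gU^g$, with real coefficients and $\beta_g>0$.

All roots of $\beta-1-\sqrt{-1}$ lie on the unit circle. Its coefficients $a_0,\dots,a_g$ therefore satisfy $a_r=\lambda\overline{a_{g-r}}$ for some $\lambda$ with $|\lambda|=1$. As $a_g$ is real and $a_0$ is not, $\lambda$ is not real. So the real coefficients $a_1,\dots,a_{g-1}$ vanish, and
\[ \beta=\beta_0+\beta_gU^g,\qquad \beta_g^2=(\beta_0-1)^2+1. \]
If $\beta_0\ne0$, then the roots of $\beta$ lie on the unit circle, so $\beta_0^2=\beta_g^2$. Hence $\beta_0=\beta_g=1$, and $s=q^{g/m}$ is a power of $p$.

If $\beta_0=0$, then $b=\sqrt2\,q^{g/m}$, so $p=2$ and $b=2^a$ for some $a$. Since $f<3a$, the prime given by Lemma~\ref{NT}(ii) divides $|T|$ by \eqref{outer}. Hence $8a-4\le ef\le2\mu f$. But $T$ has a proper subgroup of index at most $v<2^{3a}$, so $\mu f\le3a+O(1)$, a contradiction.
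\end{proof}

\subsection{The characteristic}

\begin{theorem}\label{power}
The number $s$ is a power of $p$.
\end{theorem}

\begin{proof}
In \eqref{split}, everything except $w$ and a factor with $\delta\le\eta$ is accounted for by values of polynomials. So if $\delta(w)<1$, then Lemma~\ref{runge} applies once $\eta$ is small enough. Assume from now on that $\delta(w)\ge1$. Then $\bL\ne\bM$, so $Z_0$ is large, and
\[ \delta(w)<\delta(z),\qquad \delta(\psi)\le3-\delta(w)<2\delta(z). \]
Thus the number of positive roots of $\bM$ outside $\bL$ is less than $2\dim\bZ$.

Deleting $a$ nodes from a connected Dynkin diagram of rank $r$ removes at least $a(2r-a+1)/2$ positive roots, one for each path with an end at a deleted node. This is at least $2a$ if $r\ge3$. At least $2a$ roots are also removed in types $B_2$ and $G_2$. So $T$ is $\mathsf{PSL}(2,q)$, $\mathsf{PSL}(3,q)$ or $\mathsf{PSU}(3,q)$.

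In the last two cases put $\epsilon=1$ and $\epsilon=-1$ respectively, and write $\Phi_1=q-\epsilon$, $\Phi_2=q+\epsilon$ and $\Phi_3=q^2+\epsilon q+1$. Each simple factor of $\bM$ not contained in $\bL$ contributes one column of the following table.
\[
\begin{array}{c|c|cccc}
&A_1&\multicolumn{4}{c}{A_2}\\ \hline
\text{contribution to }z&q\mp1&\Phi_1&\Phi_1^2&\Phi_1\Phi_2&\Phi_3\\
\text{contribution to }|M:\bL^F|_{p'}&q\pm1&\Phi_3&\Phi_2\Phi_3&\Phi_1\Phi_3&\Phi_1^2\Phi_2
\end{array}
\]

Suppose that there is no $b$-factor, or that the type is $A_2$ and $\Phi_2$ is the only one. Checking each column gives $\delta(\psi_c)\ge\delta(z_c)+2\delta(z_b)$. Then $2\ge\delta(\psi_c)+\delta(w_c)>2\delta(w)$, a contradiction.

For every other set of $b$-factors, checking each column gives $\delta(\psi_b)\ge\delta(z_c)$. Then
\[ 1=\delta(p^i)+\delta(\psi_b)+\delta(w_b)\ge\delta(z_c)+\delta(w_b)\ge\delta(w)\ge1, \]
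and equality holds throughout. So $p^i$ is small, $w_c\sim z_c$, and $\delta(\psi_b)=\delta(z_c)$. If $z_c$ is large, then we may include it in $C(x)$, and Lemma~\ref{runge} applies because $\delta(w_b)<1$. We are left with the case in which $z_c$, $\psi_b$ and $K$ are small, and
\[ b\sim w,\qquad c\sim p^j\psi. \]
No order factor now occurs in both $z$ and $\psi$. By the table, $z$ is a power of a single order factor $\Phi$, which is $q\mp1$, $\Phi_1$ or $\Phi_3$.

\smallskip\noindent\emph{Reduction to $k=1$.}
The number $b$ nearly divides $|T|$. This is clear if $k=1$. If $k\ge2$, then by Lemma~\ref{two} one component contains a $\pi$-derangement, and this centralises the others. By Lemma~\ref{quot}(iii), $n_\ell$ divides $c_\ell|M|_\ell^{1/k}$ for each prime $\ell$, and the claim follows.

Let $r\in\{1,2\}$ be the rank of a simple factor of $\bM$. The power of $\Phi$ in $|T|$ has degree $r$ in $q$, so $r\delta(q)\ge1$. If equality holds, then $b$ is the value of a polynomial and Lemma~\ref{runge} applies. So assume that $r\delta(q)>1$, and hence $\delta(\psi)<2r\delta(q)$.

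By the table, exactly one simple factor of $\bM$ is not contained in $\bL$. Its column is not $(\Phi_1,\Phi_3)$, since $\delta(\psi)<2\delta(z)$. So it meets $\bL$ in a maximal torus and contributes degree $2r-1$ to $\psi$. Therefore $\delta(u)<\delta(q)$.

The index of a proper subgroup of $T$ has $p'$-part with $\delta\ge\delta(q)$. This follows from Dickson's list when $r=1$, and from Lemma~\ref{LP} and Table~\ref{tab} when $r=2$. The same is then true of proper subgroups of $T^{k-1}$. As $D$ is a section of $Y\cap\bL^F$, this group projects onto $T^{k-1}$. If $k\ge2$, its derived subgroup contains a component, contrary to Lemma~\ref{components}.

So $k=1$, $\bL$ is a maximal torus, $D=1$ and $u=1$. Write $c=\lambda\psi$, where $\lambda\sim p^j$. We use the fact that $b$ divides $c-2$.

\smallskip\noindent\emph{The case $z=q\mp1$.}
Here $c=\lambda(q\pm1)$ and $\delta(\lambda)=2-\delta(q)<1$. Since $b$ nearly divides $q\mp1$, it nearly divides $\pm2\lambda-2$, which must be zero. So $c=q+1$ and $q=s^2$, as required.

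\smallskip\noindent\emph{The case $z=\Phi_1^2$.}
Here $c=\lambda\Phi_2\Phi_3$ and $0\le\delta(\lambda)=2-3\delta(q)<\frac12$. The number $\gcd(b,\Phi_1)$ has $\delta\ge\frac12$ and nearly divides $6\epsilon\lambda-2$. So $\epsilon=1$ and $\lambda=\frac13$, giving $3(c-2)=(q-1)(q^2+3q+5)$. As $b$ nearly divides $(q-1)^2$, it nearly divides $q-1$. This contradicts $\delta(q)\le\frac23$.

\smallskip\noindent\emph{The case $z=\Phi_3$.}
Again $\delta(n_p)<\frac12<\delta(q)$. Since $D=1$, we have $O_p(Y)\ne1$, so $Y$ lies in a proper parabolic subgroup by the Borel--Tits theorem. The order of such a subgroup has bounded greatest common divisor with $\Phi_3$. This contradicts the fact that $Z_0$ is large.
\end{proof}

\section{Identifying the quadrangle}\label{sec:ident}

We now have $s=p^a$, so $p\nmid v$. By Lemma~\ref{O2} and Theorem~\ref{socle}, $|K|\le2$. The stabiliser $Y$ contains a Sylow $p$-subgroup of $M$. So $O^{p'}(P)\le Y\le P$ for some parabolic subgroup $P$ of $M$ (see \cite{Sei}). By Lemma~\ref{components}, $P$ is proper in every component.

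\begin{lemma}\label{list}
We have $k=1$. Either $T=\mathsf{PSL}(2,s^2)$, or $T=\mathsf{PSp}(4,s)$ and $|M:P|=v$.
\end{lemma}

\begin{proof}
The primitive prime divisors of $p^{4a}-1$ divide $c$, and one of them divides $|T|$. If $a\to\infty$, this follows from \eqref{outer}, as $f<4a$. If $a$ is bounded, it holds because they account for a large divisor of $c$. Hence $4a\le ef$.

The $e$th cyclotomic polynomial in $q$ divides the index of every proper parabolic subgroup of $T$. So its $k$th power divides $v$, and hence divides $s^4-1$. A primitive prime divisor of $p^{ef}-1$ now shows that $ef$ divides $4a$. Thus $q^e=s^4$, and the same prime shows that $k=1$.

It follows that $\mu\le3e/4$, and Table~\ref{tab} leaves the types
\[ A_1,\ A_2,\ A_3,\ {}^2A_2,\ {}^2A_3,\ {}^2A_4,\ B_2,\ {}^2B_2,\ {}^2G_2,\ {}^2D_4,\ {}^3D_4. \]
We know that $|M:P|$ divides $v=(s+1)(s^2+1)$, where $s=q^{e/4}$, and that the quotient nearly divides $|P:O^{p'}(P)|$.
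\begin{itemize}
\item For ${}^2D_4$ and ${}^3D_4$, the least parabolic indices are $(q^2+q+1)(q^4+1)$ and $(q+1)(q^8+q^4+1)$. These exceed $v$.
\item For $A_2$, ${}^2A_3$ and ${}^2A_4$, the only parabolic indices not exceeding $v$ are $q^2+q+1$, $(q+1)(q^3+1)$ and $(q^2+1)(q^5+1)$ respectively. These do not divide $v$.
\item For ${}^2A_2$, ${}^2B_2$ and ${}^2G_2$, the quotient is $s+1$. It does not nearly divide $q^2-1$, $q-1$ and $q-1$ respectively.
\item For $A_3$, the group $T$ would be $2$-transitive on the points of $\Q$.
\end{itemize}
This leaves $A_1$, with $q=s^2$, and $B_2$, with $q=s$ and $|M:P|=v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $T=\mathsf{PSp}(4,s)$. Then $K=1$, and $T$ acts on the points of $\Q$ as it does on those of $\mathsf W(3,s)$ or $\mathsf Q(4,s)$, with subdegrees $1$, $s(s+1)$ and $s^3$. There is only one invariant graph of valency $s(s+1)$, and the lines are its maximal cliques. So $\Q$ is one of these two quadrangles.

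Now suppose that $T=\mathsf{PSL}(2,s^2)$. Then $G$ has a normal subgroup that is a quotient of $H=\mathsf{SL}(2,s^2)$. Each point stabiliser in $H$ lies between a Sylow $p$-subgroup and its normaliser. The fixed sets of the $c$ Sylow $p$-subgroups therefore partition the points into sets of size $b$, which we call \emph{fibres}. Each Sylow $p$-subgroup is semiregular outside its own fibre.

A point $\alpha$ has $s^2+s$ neighbours. At most $s$ lie in its fibre, and the number outside is a multiple of $s^2$. So the fibres are lines, and $H_\alpha$ is transitive on the $s^2$ neighbours of $\alpha$ outside its fibre.

Given two points on a line that is not a fibre, apply this to a third point of the line. We see that the two points lie in the same $H$-orbit. Two non-collinear points have a common neighbour outside both of their fibres, so they also lie in the same orbit. Hence $H$ is transitive on points.

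Let $W$ be the natural module for $H$. A point stabiliser has index $s+1$ in a Borel subgroup. So the points can be identified with the one-dimensional $\mathbb F_s$-subspaces of $W$, and the fibres with the one-dimensional $\mathbb F_{s^2}$-subspaces. The ordered collinear pairs in different fibres form a single $H$-orbit. Hence there is $\xi\ne0$ such that distinct points $\langle w_1\rangle$ and $\langle w_2\rangle$ are collinear exactly when $\det(w_1,w_2)\in\xi\mathbb F_s$.

Composing the determinant with an $\mathbb F_s$-linear functional whose kernel is $\xi\mathbb F_s$ gives a nondegenerate alternating form on the four-dimensional $\mathbb F_s$-space $W$. Collinearity is orthogonality for this form, so $\Q$ is $\mathsf W(3,s)$, and $H$ induces $\mathsf{PSL}(2,s^2)$ on it.
\end{proof}

\end{document}
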